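\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CER}{\mathrm{CER}}
\newcommand{\val}{\operatorname{val}}
\DeclareMathOperator*{\argmax}{argmax}

\title{Two Matrices Suffice for Spectral Graph Matching at Constant Noise}
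\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spectral methods are among the oldest tools for matching the vertices of two correlated graphs. For correlated Erd\H{o}s--R\'enyi graphs on $n$ vertices, they were known to succeed only when the fraction $\delta$ of differing edges tends to zero and the average degree $np$ exceeds a large power of $\log n$.

We remove both restrictions by representing each graph with two matrices, its adjacency matrix and its degree matrix. We weight the Kronecker product of the centered adjacency matrices by a function of the degrees, compute one eigenvector, and match each vertex to the largest entry in its row. For every $\delta$ below an absolute constant, this recovers the hidden matching \emph{exactly} whenever $np(1-\delta)\ge(1+\varepsilon)\log n$ and $p\le 1/2$. This is the information theoretic threshold, and it is reached without seeds and without a clean-up stage. It follows that correlated Gaussian matrices can also be matched spectrally at constant noise. The proof rests on a moment bound for pairs of walks whose weights depend on the degrees of the underlying graphs.
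\end{abstract}
\maketitle

\section{Introduction}

Spectral algorithms have been used to match graphs for several decades. Well-known examples are the method of Umeyama~\cite{Ume}, the affinity matrix method of Leordeanu and Hebert~\cite{LH}, IsoRank~\cite{SXB}, and EigenAlign~\cite{Feizi}. Each of them uses eigenvectors to give a score to every pair $(i,j)$, where $i$ is a vertex of the first graph and $j$ is a vertex of the second. The scores are then rounded to a matching.

The standard model for comparing such algorithms is the \emph{correlated Erd\H{o}s--R\'enyi model}~\cite{PG}. Two random graphs with edge density $p$ share all but about a $\delta$ fraction of their edges, and the vertices of one of them are relabeled by an unknown permutation. The \emph{exact recovery problem} is to find this permutation with high probability.

Spectral algorithms have so far been shown to tolerate very little noise in this model. Aligning the leading eigenvectors of the two graphs breaks down at polynomially small noise, as was proved for the Gaussian version of the model in~\cite{GLM}. The known guarantees for the doubly stochastic relaxation also require polynomially small noise~\cite{VWM,MVVW}. The strongest spectral result is due to Fan, Mao, Wu and Xu~\cite{FMWX1,FMWX2}, whose algorithm GRAMPA uses all pairs of eigenvectors of the two adjacency matrices. They prove exact recovery when $np\ge(\log n)^{C}$ and $\delta\le(\log n)^{-C}$ for a suitable constant $C$.

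Constant noise has instead been handled by combinatorial and iterative algorithms. Following the degree profile method of~\cite{DMWX}, Mao, Rudelson and Tikhomirov~\cite{MRT} achieved exact recovery in sparse graphs for small constant $\delta$ by comparing neighborhoods of radius $\Theta(\log\log n)$. Mao, Wu, Xu and Yu~\cite{MWXY} counted trees of logarithmic size, and reached the information theoretic threshold whenever the squared edge correlation exceeds Otter's constant $0.338\ldots$. Both algorithms first find an approximate matching and then repair it in a separate stage. Ding and Li~\cite{DL} allow any constant correlation when the average degree is polynomial, and~\cite{CWY} gives a nearly quadratic-time algorithm based on local tree tests. Determining the reach of spectral methods is one of the directions singled out in the recent survey of Massouli\'e~\cite{Mas}. In community detection, a single rounded eigenvector is known to attain the exact recovery threshold~\cite{AFWZ}. The corresponding question for graph matching is the following.
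\begin{quote}
\emph{Can a spectral algorithm match correlated random graphs at constant noise? If so, can it do this down to the information theoretic threshold?}
\end{quote}
We answer both parts affirmatively. Our results are as follows.
\begin{enumerate}
\item We give a spectral algorithm built from the adjacency and degree matrices of the two graphs. For all $\delta$ below an absolute constant, it achieves exact recovery at every density from the information theoretic threshold up to $p=1/2$ (Theorem~\ref{thm:main}). It also matches Gaussian matrices at constant noise (Corollary~\ref{cor:gauss}).
\item We show that the underlying operator has a constant spectral gap, and we control every entry of its leading eigenvector (Theorem~\ref{thm:structure}). The entries indexed by wrong pairs tend to zero uniformly, while those indexed by correct pairs stay bounded away from zero.
\end{enumerate}
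We are not aware of an earlier spectral algorithm that provably works at constant noise, or at average degree of order $\log n$.

\subsection{Model and Objective.}
We identify a graph on $[n]$ with its adjacency matrix.

\begin{definition}[Correlated Erd\H{o}s--R\'enyi model]
Let $p\in(0,1/2]$, $\delta\in[0,1/2]$, and let $\pi$ be a permutation of $[n]$. We write $(G,G')\sim\CER_n(p,\delta,\pi)$ if the pairs $(G_{ij},G'_{\pi(i)\pi(j)})$, $i<j$, are independent, and each of them equals
\begin{itemize}
\item[$\triangleright$] $(1,1)$ with probability $p(1-\delta)$,
\item[$\triangleright$] $(1,0)$ and $(0,1)$ with probability $p\delta$ each,
\item[$\triangleright$] $(0,0)$ with the remaining probability.
\end{itemize}
\end{definition}
The parameters may depend on $n$. Each graph is marginally $G(n,p)$. We set
\[
d=np(1-p),\qquad \rho=1-\frac{\delta}{1-p},
\]
so that $\rho\in[1-2\delta,1]$ is the correlation coefficient of corresponding edges.

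\begin{definition}[Exact recovery]
An estimator $\hat\pi=\hat\pi(G,G')$ achieves \emph{exact recovery} if $\PR(\hat\pi=\pi)\to1$ as $n\to\infty$.
\end{definition}

\subsection{Information Theoretic Boundary.}
The threshold for exact recovery with unlimited computation is known. We quote its negative side for comparison; it is not used in our proofs.

\begin{theorem}[Information theoretic threshold \cite{CK,WXY}]\label{thm:it}
Fix $\varepsilon>0$, let $\pi$ be uniformly random, and let $(G,G')\sim\CER_n(p,\delta,\pi)$. If $np(1-\delta)\le(1-\varepsilon)\log n$, then $\PR(\hat\pi=\pi)\to0$ for every estimator $\hat\pi$.
\end{theorem}

\subsection{Spectral Algorithms.}
Let $J$ be the all-ones matrix. The first matrix attached to each graph is its centered and scaled adjacency matrix,
\[
A=\frac{G-p(J-I)}{\sqrt d},\qquad B=\frac{G'-p(J-I)}{\sqrt d}.
\]
The second is its diagonal degree matrix, denoted by $D$ for $G$ and by $D'$ for $G'$. We regard an $n\times n$ matrix as a vector indexed by pairs. Thus $A\otimes B$ is the operator $X\mapsto AXB$, and $D\otimes I-I\otimes D'$ multiplies $X_{ij}$ by the degree difference $D_{ii}-D'_{jj}$. We apply a step function to the second operator and compose the two.

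\begin{definition}[Matching operator]\label{def:operator}
Given $\eta\in(0,1)$, define the weights
\[
W_{ij}=\begin{cases}1&\text{if }|D_{ii}-D'_{jj}|\le\eta\sqrt d,\\ \eta&\text{otherwise.}\end{cases}
\]
Let $\cW$ be the operator $X\mapsto W\circ X$ of entrywise multiplication by $W$. The \emph{matching operator} is
\[
\cT=(A\otimes B)\cW,\qquad\text{that is,}\qquad \cT X=A(W\circ X)B .
\]
\end{definition}
The operator $\cT$ has real eigenvalues, since it is similar to the symmetric operator
\[
\cM=\cW^{1/2}(A\otimes B)\cW^{1/2}.
\]

\begin{algo}[\textsc{Spectral-Match}]\label{alg}
\emph{Input:} graphs $G,G'$ on $[n]$ and parameters $p,\eta$. \emph{Output:} a map $\hat\pi:[n]\to[n]$.
\begin{enumerate}
\item Compute an eigenvector $Y\in\R^{n\times n}$ for the largest eigenvalue of $\cT$.
\item Return $\hat\pi(i)=\argmax_{j}|Y_{ij}|$ for each $i\in[n]$.
\end{enumerate}
\end{algo}
Operators of this general form are used in practice. The affinity matrices of~\cite{LH} are indexed by pairs of vertices, and~\cite{ZT} weights a Kronecker product by the agreement of vertex attributes. In Algorithm~\ref{alg} the only attribute is the degree, so no side information is needed.

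\begin{theorem}[\textsc{Spectral-Match} is optimal at small constant noise]\label{thm:main}
There are absolute constants $\eta,\delta_0>0$ with the following property. Fix $\varepsilon>0$, and let $(G,G')\sim\CER_n(p,\delta,\pi)$ with
\begin{equation}\label{eq:threshold}
\delta\le\delta_0\qquad\text{and}\qquad np(1-\delta)\ge(1+\varepsilon)\log n .
\end{equation}
Then Algorithm~\ref{alg} achieves exact recovery.
\end{theorem}
The algorithm does not use $\delta$ or $\varepsilon$, and $\delta_0$ does not depend on $\varepsilon$. By Theorem~\ref{thm:it}, the second condition in \eqref{eq:threshold} is sharp for each $\delta\le\delta_0$. We deduce Theorem~\ref{thm:main} from the following description of the eigenvector.

\begin{theorem}[The leading eigenvector]\label{thm:structure}
There are absolute constants $\eta,\delta_0,C_0>0$ with the following property. Let $(G,G')\sim\CER_n(p,\delta,\pi)$ with $\delta\le\delta_0$ and $np\ge\log n$. Then with high probability:
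\begin{enumerate}
\item The largest eigenvalue $\lambda$ of $\cT$ lies in $[0.97,1.01]$. The other $n^2-1$ eigenvalues lie in $[-0.01,0.01]$.
\item The leading eigenvector $Y$ can be scaled so that $\frac\rho n\sum_iW_{i\pi(i)}Y_{i\pi(i)}=\lambda$. In this scaling,
\[
|Y_{ij}|\le C_0d^{-1/16}\qquad\text{whenever } j\ne\pi(i).
\]
If $d\ge C_0\log n$, then also $|Y_{i\pi(i)}-1|\le 1/24$ for all $i$.
\item If \eqref{eq:threshold} holds for a fixed $\varepsilon>0$, then in the same scaling $Y_{i\pi(i)}\ge c(\varepsilon)$ for all $i$, where $c(\varepsilon)>0$ depends only on $\varepsilon$.
\end{enumerate}
\end{theorem}

For Gaussian matrices, the best earlier spectral guarantee requires $\sigma=O(1/\log n)$ in the notation below~\cite{FMWX1}.

\begin{corollary}[Gaussian matrices]\label{cor:gauss}
Let $X,X'$ be symmetric matrices with $X'_{\pi(i)\pi(j)}=X_{ij}+\sigma\xi_{ij}$ for $i<j$, where the $X_{ij}$ and $\xi_{ij}$ are independent standard Gaussians. Let $G,G'$ be the graphs of the positive off-diagonal entries of $X,X'$. If $0\le\sigma\le3\delta_0$, then Algorithm~\ref{alg} with $p=1/2$ achieves exact recovery.
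\end{corollary}

\begin{remark}[The roles of the two matrices]
If the weights are constant, then $\cT$ is a multiple of $A\otimes B$. Every eigenvector for a simple eigenvalue then has rank one, and we are back to aligning one eigenvector of $A$ with one of $B$, as in~\cite{GLM}. On the other hand, the degree test in Definition~\ref{def:operator} is passed by a constant fraction of all pairs, so it leaves a typical vertex with order $n$ candidates.
\end{remark}

\begin{remark}[Running time]
By Theorem~\ref{thm:structure}(1), $O(\log n)$ steps of the power method from a Gaussian start approximate the direction of $Y$ to within $n^{-3}$, with high probability. By parts (2) and (3), this accuracy suffices for the rounding. One application of $\cT$ takes $O(n^2d)$ arithmetic operations, or two dense matrix multiplications. When $d=O(\log n)$, the whole algorithm takes $O(n^2\log^2n)$ operations.
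\end{remark}

\subsection{Proof Ideas}
Suppose that $\pi$ is the identity. The argument has two main steps, and one more is needed close to the threshold.

\smallskip
\noindent\textbf{Step 1: The weights shrink the noise and preserve the signal.}
We write $A\otimes B$ as a rank-one operator, with eigenvector $I$ and eigenvalue $\rho$, plus a noise operator. The noise has norm about $4$ when $d\gg\log n$, so the signal is not visible in the extreme eigenvalues. If $\delta$ is much smaller than $\eta^2$, then most correct pairs have weight $1$, whereas a wrong pair has expected weight $O(\eta)$. We show that weighting makes the noise as small as we like while hardly changing the signal. The eigenvector is then given by a Neumann series in the weighted noise. We bound this series entry by entry using high moments, an approach used for matrices with independent entries in~\cite{EKYY,EBW}.

\smallskip
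\noindent\textbf{Step 2: Walks on pairs.}
The moments are sums over pairs of walks, one in each graph. We count them by an encoding in the style of F\"uredi and Koml\'os~\cite{FK}. Two difficulties arise. First, the weights are functions of the same edges as $A$ and $B$, so an edge that is used only once need not have zero contribution. We hide the effect of such an edge on the degrees inside the fluctuations of edges that the walks do not visit. Second, the walks have length of order $\log n$, which may be comparable to $d$, and the weights give no gain while the two walks travel together. We introduce statistics of the walks that account for every step, and we obtain a gain from each of them.

\smallskip
\noindent\textbf{Reaching the threshold.}
When $d$ is of order $\log n$, some vertices have few common neighbors in the two graphs, and $Y_{ii}$ need not be close to $1$. We compare $Y$ with $\cT^tI$ for a large constant $t$. The error is $O(t\cdot100^{-t})$, while counting walks in $G\cap G'$ bounds every diagonal entry of $\cT^tI$ below by a multiple of $3^{-t}$.

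\subsection{Discussion}
Theorem~\ref{thm:main} is sharp in the density, but not in the noise. The constant $\delta_0$ produced by our proof is very small, and the non-spectral algorithms of~\cite{MWXY,DL} tolerate more noise. It would be interesting to determine the largest noise level that degree weights can handle. One may also let the weights depend on neighborhoods of bounded radius. We do not know whether the resulting algorithms approach Otter's threshold as the radius grows.

\subsection{Notation.}
Algorithm~\ref{alg} commutes with relabeling the vertices of $G'$, so from now on $\pi$ is the identity. We always assume $np\ge\log n$, which gives $\frac12\log n\le d\le n$. Logarithms are natural. The letter $C$ denotes an absolute constant that may change from line to line. For an edge $e$ of the complete graph, put $Z_e=(G_e,G'_e)\in\{0,1\}^2$.

A pair $s=(i,j)\in[n]^2$ is called a \emph{state}. It is \emph{diagonal} if $i=j$. We write $\iota$ for the identity matrix regarded as a vector, so $\iota$ is the indicator of the diagonal states. We set
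\[
\chi(s)=1\ \text{ if $s$ is diagonal},\qquad \chi(s)=d^{-1/16}\ \text{ otherwise}.
\]
The Euclidean and operator norms are denoted by $\|\cdot\|$, and the largest absolute entry of a vector by $\|\cdot\|_\infty$. For a signed measure $\nu$ on a countable set, $\|\nu\|_1=\sum_y|\nu(y)|$.

\subsection{Organization}
Section~\ref{sec:walks} proves the moment bound on which everything else depends. Section~\ref{sec:entrywise} turns it into a spectral gap and entrywise estimates, which gives parts (1) and (2) of Theorem~\ref{thm:structure}. Section~\ref{sec:performance} treats logarithmic degrees and completes the proofs of the main results. Two auxiliary lemmas are proved in the appendices.

\section{Geometry of Walks on Pairs}\label{sec:walks}

Define the symmetric \emph{noise operator} $\cN$ by
\[
\cN_{(i,j),(i',j')}=A_{ii'}B_{jj'}-\frac\rho n\,\one\{i=j,\ i'=j',\ i\ne i'\}.
\]
If $\cP$ denotes the coordinate projection onto the diagonal states, then
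\begin{equation}\label{eq:decomp}
A\otimes B=\frac\rho n\,\iota\iota^{\mathsf T}+\cN-\frac\rho n\,\cP .
\end{equation}
The goal of this section is the following estimate. It does not require $\delta$ to be small.

\begin{proposition}[Moment bound]\label{prop:moment}
For every $\theta\in(0,1)$ there are $\eta\in(0,1)$, $K\ge1$ and $n_0$ such that the following holds for $n\ge n_0$. Put $\Lambda=\exp(K\log n/d)$. For every state $s$ and all integers $q,t\ge1$ with $qt\le20\log n$,
\begin{align}
\big|\E\big[((\cN\cW)^t)_{ss}\big]\big|&\le\Lambda\theta^t,\label{eq:closed}\\
\big|\E\big[\big(((\cN\cW)^t\iota)_s\big)^q\big]\big|&\le\big(\Lambda\theta^t\chi(s)\big)^q.\label{eq:open}
\end{align}
\end{proposition}

In Section~\ref{sec:systems} we expand both sides into systems of walks and record their statistics. In Section~\ref{sec:shapes} we count the systems up to relabeling, and in Section~\ref{sec:value} we bound the expected value of one system. The two bounds are combined in Section~\ref{sec:sum}. Throughout this section we fix $s=(i,j)$, $q$ and $t$, and write
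\[
L=2qt\le40\log n .
\]
The constants $C$ in this section do not depend on $\theta$ or $\eta$.

\subsection{Systems and their Statistics.}\label{sec:systems}
A \emph{trajectory} is a sequence of states $s_\tau=(i_\tau,j_\tau)$, $0\le\tau\le t$, such that $s_0=s$ and such that $i_\tau\ne i_{\tau-1}$ and $j_\tau\ne j_{\tau-1}$ for $\tau\ge1$. Its value is $\prod_{\tau=1}^t\cN_{s_{\tau-1}s_\tau}W_{s_\tau}$.

An \emph{open system} is a list of $q$ trajectories, each ending at a diagonal state. A \emph{closed system} is one trajectory ending at $s$; in this case we take $q=1$. The value $\val(\omega)$ of a system $\omega$ is the product of the values of its trajectories. Since $A$ and $B$ have zero diagonal, the expectation in \eqref{eq:closed} is the sum of $\E\val(\omega)$ over closed systems. Likewise, the expectation in \eqref{eq:open} is the sum over open systems.

\smallskip
\noindent\textbf{Factors.}
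The step from $s_{\tau-1}$ to $s_\tau$ makes two \emph{traversals}, one of $e=\{i_{\tau-1},i_\tau\}$ and one of $e'=\{j_{\tau-1},j_\tau\}$. A system thus has $L$ traversals. The step is \emph{diagonal} if both of its states are diagonal, in which case $e=e'$. Put
\[
a_e=G_e-p,\qquad b_e=G'_e-p,\qquad c_e=a_eb_e-\E[a_eb_e].
\]
Then $d\cdot\cN_{s_{\tau-1}s_\tau}$ equals $c_e$ for a diagonal step, and $a_eb_{e'}$ for any other step. Accordingly, a diagonal step places one \emph{factor} on $e$, and any other step places one factor on $e$ and one on $e'$. Each factor $\varphi$ on an edge $e$ is a function of $Z_e$ and satisfies
\begin{equation}\label{eq:factor}
\E\varphi=0,\qquad|\varphi|\le1,\qquad\E\varphi^2\le d/n .
\end{equation}
An edge is \emph{lonely} if it carries exactly one factor.

\smallskip
\noindent\textbf{The core.}
Let $H$ be the graph of all vertices and edges used by the system, and let $m_e$ be the number of traversals of $e$. The vertices $i$ and $j$, which may coincide, are the \emph{roots}. Let $v$ be the number of other vertices of $H$, and put
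\[
x=|E(H)|-v .
\]
Every component of $H$ contains a root, so $x\ge0$.

Repeatedly deleting non-root vertices of degree one leaves the \emph{core} of $H$. The deleted vertices and edges are called \emph{pendant}. They form trees hanging from the core, and ``down'' will mean away from the core. Non-root vertices of the core have core degree at least two, and
\[
\sum_{w\text{ non-root in the core}}(\deg_{\rm core}(w)-2)+\sum_{w\text{ root}}\deg_{\rm core}(w)=2x .
\]
Hence all core degrees are at most $2x+2$, and those of the roots are at most $2x$.

Let $h$ be one plus the number of non-root leaves of $H$. Every vertex has at most $h-1$ pendant children, so it meets at most $h$ pendant edges.

\smallskip
\noindent\textbf{The tour.}
We order and orient the traversals as follows. For each trajectory in turn, we follow $i_0,i_1,\dots,i_t$ and then $j_t,j_{t-1},\dots,j_0$. This \emph{tour} consists of $q$ walks from $i$ to $j$ if the system is open, and of two closed walks based at roots if it is closed. In both cases, each pendant edge is first traversed downwards, and it is traversed equally often in the two directions.

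A downward traversal of a pendant edge is \emph{new} if it is the first traversal of that edge. It is \emph{forced} if it is the second-coordinate traversal of a diagonal step. Such a traversal reverses the first-coordinate traversal of the same step, which comes earlier in the tour, so it is never new. All other downward traversals are \emph{free}.

\begin{definition}[Statistics of a system]
The statistics of a system are $x$, $h$, and the following numbers:
\begin{itemize}
\item[$\triangleright$] $u$, the number of non-root vertices that occur in some off-diagonal state;
\item[$\triangleright$] $k$, the number of lonely pendant edges;
\item[$\triangleright$] $r$ and $f$, the numbers of free and of forced traversals, respectively;
\item[$\triangleright$] $g=\sum_{e\text{ in the core}}\big(m_e-2+\one\{e\text{ is lonely}\}\big)$.
\end{itemize}
\end{definition}
An edge with $m_e=1$ is lonely, so every summand of $g$ is nonnegative. The pendant edges have in total $2(r+f)$ traversals beyond their first two. Writing $k^\circ$ for the number of lonely core edges, we obtain
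\begin{equation}\label{eq:length}
L+k^\circ=2|E(H)|+g+2r+2f .
\end{equation}

\begin{lemma}\label{lem:stats}
Every system satisfies the following.
\begin{enumerate}
\item $L\le4(x+u+g+k+r+f)$.
\item $h\le u+f+q+1$.
\item If the system is open and $i\ne j$, then $q\le g+4x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reveal the trajectories one after another, step by step. Each step adds at least as many edges to $H$ as vertices. So the difference between the numbers of edges and of non-root vertices increases weakly from $0$ to $x$.

Let $w$ be one of the $v-u$ non-root vertices that occur only in diagonal states. Consider the step that first reaches $(w,w)$. If this step starts at an off-diagonal state, then it adds two edges and one vertex. This happens for at most $x$ vertices $w$.

Otherwise the step is diagonal, and it places a factor $c_e$ on an edge $e$ not used before. Different vertices $w$ give different edges $e$. Either $e$ is lonely and $m_e=2$, or $m_e\ge3$. If $e$ is in the core, it contributes at least one to $g$ in both cases. If $e$ is pendant, it contributes to $k$ in the first case and to $r+f$ in the second. Therefore
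\[
v\le u+x+g+k+r+f .
\]
By \eqref{eq:length} we have $L\le2(v+x)+g+2r+2f$, and (1) follows.

(2) Let $w$ be a non-root leaf that occurs only in diagonal states, and let $w'$ be its neighbor. For at most $q$ such leaves, $(w,w)$ is the last state of a trajectory. For any other, some step goes from $(w,w)$ to $(w',w')$. In the tour, the second-coordinate traversal of this step goes from $w'$ down to $w$, and it is forced. So $H$ has at most $u+q+f$ non-root leaves.

(3) Each of the $q$ walks of the tour contains a path from $i$ to $j$, and this path lies in the core. Hence each walk traverses one of the at most $2x$ core edges at $i$. These edges have at most $g+4x$ traversals in total.
\end{proof}

\subsection{Counting Shapes.}\label{sec:shapes}
Two systems have the same \emph{shape} if they differ by a permutation of $[n]$ that fixes the roots. The statistics depend only on the shape, and a shape contains at most $n^v$ systems.

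\begin{lemma}\label{lem:count}
The number of shapes of open systems, or of closed systems, with given values of $x,r,h$ is at most
\[
C^L(L+2)^{2x}(x+1)^Lh^r .
\]
\end{lemma}

\begin{proof}
We describe a code that determines the shape. First specify the core up to isomorphism. It consists of a spanning forest with one root in each tree, together with $x$ further edges. The forest has at most $L$ non-root vertices, so the Catalan bound gives at most $C^L$ choices for it. There are at most $(L+2)^{2x}$ choices for the further edges.

Next, record the type of each traversal in the tour: core, upward, new, forced or free. This gives at most $5^L$ choices. For a core traversal, also record its endpoint among the at most $2x+2$ core neighbors of the current vertex. For a free traversal, record its endpoint among the at most $h$ children of the current vertex found so far, listed in order of discovery.

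Every other endpoint is determined. An upward traversal goes to the parent, a new traversal goes to a fresh vertex, and a forced traversal reverses a known earlier traversal. Thus the code determines the tour up to relabeling, and the tour determines the system.
\end{proof}

\subsection{The Expected Value of a System.}\label{sec:value}
If the weights were deterministic, a lonely edge would make $\E\val(\omega)$ vanish. In our setting the edge also affects the degrees of its two endpoints. The next lemma bounds this effect when each endpoint has $m$ further independent pairs. Its proof is in Appendix~\ref{app:smooth}.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $Z$ be a random element of $\{0,1\}^2$, and let $\varphi$ satisfy $\E\varphi(Z)=0$. Let $S$ and $S'$ each be a sum of $m\ge1$ copies of $Z$, with all copies and $Z$ independent. Define a signed measure on $\Z^2\times\Z^2$ by
\[
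\nu(y,y')=\E\big[\varphi(Z)\one\{S+Z=y,\ S'+Z=y'\}\big].
\]
Then $\|\nu\|_1\le4\sqrt{\E[\varphi(Z)^2]/m}$.
\end{lemma}

\begin{lemma}\label{lem:value}
If $n$ is large enough in terms of $\eta$, then every system $\omega$ satisfies
\[
n^v\,|\E\val(\omega)|\le C^L(x+1)^L\,n^{-x}\,\eta^{u/2}\,d^{-g/2-r-f}\,(h/d)^{k/2}.
\]
\end{lemma}

\begin{proof}
For $w\in V(H)$, let $\Delta_w=(D_{ww},D'_{ww})=\sum_{z\ne w}Z_{\{w,z\}}$. We have
\[
\val(\omega)=d^{-L/2}\cdot(\text{product of all factors})\cdot\Phi\big((\Delta_w)_{w\in V(H)}\big),
\]
where $\Phi:(\Z^2)^{V(H)}\to[0,1]$ is the product of the weights, viewed as a function of the degrees.

For each $w\in V(H)$, we choose the following disjoint sets of pairs $\{w,z\}$ with $z\notin V(H)$:
\begin{itemize}
\item[$\triangleright$] a \emph{reserve} of $\lceil n/4\rceil$ pairs;
\item[$\triangleright$] for each lonely core edge $e\ni w$, a \emph{block} of $\lceil n/(16(x+1))\rceil$ pairs;
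\item[$\triangleright$] for each lonely pendant edge $e\ni w$, a \emph{block} of $\lceil n/(8h)\rceil$ pairs.
\end{itemize}
The vertex $w$ meets at most $2x+2$ core edges and $h$ pendant edges. So these sets use at most $n/2+O(L)$ pairs, out of at least $n-L-2$ available ones. Each chosen pair contains exactly one vertex of $H$. Let $U_w$ and $S_{w,e}$ be the sums of the variables $Z$ over the reserve and over the blocks.

Condition on all variables $Z$ outside the reserves, the blocks and the lonely edges. Then
\[
\Delta_w=y_w+U_w+\sum_{e\ni w,\ e\text{ lonely}}(S_{w,e}+Z_e),
\]
where $y_w$ is fixed by the conditioning. So are the factors on the edges that are not lonely. We now average in three stages.

\smallskip
\noindent\emph{Reserves.}
Put $\bar\Phi(y)=\E\Phi(y+U)$, where $U=(U_w)_{w\in V(H)}$. Each coordinate of $U_w$ is $\mathrm{Bin}(\lceil n/4\rceil,p)$, and all its point probabilities are at most $C/\sqrt d$. Once $\eta\sqrt d\ge1$, it falls in any given interval of length $2\eta\sqrt d$ with probability at most $C\eta$. Thus, for $w\ne w'$, averaging the weight of $(w,w')$ or of $(w',w)$ over $U_w$ alone gives at most $C\eta$. This holds for all values of $y$ and $U_{w'}$.

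Form an auxiliary graph by joining the two coordinates of each off-diagonal state $s_\tau$ with $\tau\ge1$. It has at least $u$ non-isolated vertices, so it contains a forest with $\lceil u/2\rceil$ edges. Keep one weight for each edge of this forest, and bound all other weights by $1$. Integrating out the leaves of the forest one at a time gives
\begin{equation}\label{eq:reserve}
\sup_y\bar\Phi(y)\le(C\eta)^{\lceil u/2\rceil}\le C^L\eta^{u/2}.
\end{equation}

\smallskip
\noindent\emph{Lonely edges.}
For a lonely edge $e=\{w,w'\}$, let $\nu_e$ be the measure of Lemma~\ref{lem:smooth} for the factor on $e$ and the triple $(Z_e,S_{w,e},S_{w',e})$. These triples are independent of each other and of $U$. Hence the conditional expectation of $\Phi$ times the lonely factors is an integral of values of $\bar\Phi$ against the product measure $\bigotimes_e\nu_e$. Its absolute value is at most $\sup\bar\Phi\cdot\prod_e\|\nu_e\|_1$. By Lemma~\ref{lem:smooth} and \eqref{eq:factor},
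\[
\|\nu_e\|_1\le16\,\frac dn\cdot\begin{cases}\sqrt{(x+1)/d}&\text{if $e$ is in the core},\\ \sqrt{h/d}&\text{if $e$ is pendant}.\end{cases}
\]
These bounds and \eqref{eq:reserve} do not depend on the conditioning.

\smallskip
\noindent\emph{Other edges.}
An edge of $H$ that is not lonely carries at least two factors. By \eqref{eq:factor} and Cauchy--Schwarz, the expected absolute value of their product is at most $d/n$. Different edges are independent.

\smallskip
Combining the three stages,
\[
|\E\val(\omega)|\le C^L\eta^{u/2}\,d^{-L/2}\Big(\frac dn\Big)^{|E(H)|}\Big(\frac{x+1}d\Big)^{k^\circ/2}\Big(\frac hd\Big)^{k/2}.
\]
The lemma follows from $|E(H)|=v+x$, the bound $k^\circ\le L$, and \eqref{eq:length}.
\end{proof}

\subsection{Summing over Systems.}\label{sec:sum}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Fix the values of the seven statistics. Let $\Sigma$ be the sum of $|\E\val(\omega)|$ over the open systems, or over the closed systems, with these values. Lemmas~\ref{lem:count} and~\ref{lem:value} give
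\[
\Sigma\le C^L(L+2)^{2x}(x+1)^{2L}n^{-x}\cdot\eta^{u/2}d^{-g/2-f}(h/d)^{r+k/2}.
\]
Since $x+1\le320\exp(x/320)$ and $L\le40\log n$, we have $(x+1)^{2L}\le C^Ln^{x/4}$. Also $(L+2)^2\le n^{1/4}$ for large $n$. Using $d\le n$, we get
\begin{equation}\label{eq:sigma}
\Sigma\le C^L\,\eta^{u/2}\,d^{-(x+g)/2-f}\,(h/d)^{r+k/2}.
\end{equation}

The ratio $h/d$ need not be small. However, Lemma~\ref{lem:stats}(2) shows that a large value of $h$ is paid for by $u$, $f$ or $q$. Let $\gamma\in(0,1)$ be a constant to be chosen, and put
\[
K=\frac{80}\gamma,\qquad\eta=\gamma\exp(-2K),\qquad\Gamma=\sqrt\Lambda=\exp\Big(\frac{40\log n}{\gamma d}\Big)\le\exp(K).
\]
Apply $z\le\exp(z)$ with $z=h/(\gamma d)$, and use $r+k/2\le L\le40\log n$. This gives
\[
(h/d)^{r+k/2}\le\gamma^{r+k/2}\,\Gamma^h\le\gamma^{(r+k)/2}\,\Gamma^{u+f}\Lambda^q,
\]
where the last step uses Lemma~\ref{lem:stats}(2) and $q+1\le2q$.

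We have $\Gamma\sqrt\eta\le\sqrt\gamma$. For large $n$ we also have $\Gamma/d\le\sqrt\gamma$ and $d^{-1/4}\le\sqrt\gamma$. Therefore \eqref{eq:sigma} and Lemma~\ref{lem:stats}(1) yield
\[
\Sigma\le C^L\Lambda^q\,d^{-(x+g)/4}\,\gamma^{(x+u+g+k+r+f)/2}\le(C\gamma^{1/8})^L\Lambda^q\,d^{-(x+g)/4}.
\]
The last factor is at most $1$. For open systems it is at most $\chi(s)^q$, by Lemma~\ref{lem:stats}(3).

Each statistic is an integer between $0$ and $L+1$, so there are at most $(L+2)^7\le C^L$ choices of values. Summing over them only changes the constant $C$, which does not depend on $\gamma$. Choose $\gamma$ so that $(C\gamma^{1/8})^2\le\theta$. Since $L=2qt$, this proves \eqref{eq:closed} and \eqref{eq:open}.
\end{proof}

\section{Entrywise eigenvector bounds}\label{sec:entrywise}

We now fix the constants. Take $\theta=1/400$, let $\eta$ and $K$ be given by Proposition~\ref{prop:moment}, and set
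\[
\kappa=4\theta=\frac1{100},\qquad\delta_0=\frac{\eta^2}{800},\qquad C_0=\exp(2K).
\]
Then $1\le\Lambda\le C_0$ always, and $\Lambda\le2$ when $d\ge C_0\log n$. By \eqref{eq:decomp},
\begin{equation}\label{eq:T}
\cT=\frac\rho n\,\iota\iota^{\mathsf T}\cW+\cR,\qquad\text{where}\quad\cR=\Big(\cN-\frac\rho n\cP\Big)\cW .
\end{equation}
Put $\zeta=\cW^{1/2}\iota$ and $\widehat\cR=\cW^{1/2}\cR\cW^{-1/2}$. The operator $\widehat\cR$ is symmetric, and
\begin{equation}\label{eq:M}
\cM=\frac\rho n\,\zeta\zeta^{\mathsf T}+\widehat\cR .
\end{equation}
The next two lemmas deal with the two terms of this decomposition.

\begin{lemma}[The noise is small]\label{lem:noise}
With high probability, $\|\widehat\cR\|\le\kappa$ and
\begin{equation}\label{eq:powers}
|(\cR^t\iota)_s|\le2\Lambda\kappa^t\chi(s)\qquad\text{for all $t\ge0$ and all states $s$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\widehat\cN=\cW^{1/2}\cN\cW^{1/2}$. For $t=2\lceil5\log n\rceil$, the bound \eqref{eq:closed} gives
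\[
\E\|\widehat\cN\|^t\le\E\operatorname{tr}(\cN\cW)^t\le n^2C_0\theta^t .
\]
By Markov's inequality, $\|\widehat\cN\|\le2\theta$ with high probability. Since $\|\widehat\cR-\widehat\cN\|\le1/n$, it follows that $\|\widehat\cR\|\le3\theta\le\kappa$.

Next we show that, with high probability,
\begin{equation}\label{eq:Npowers}
|((\cN\cW)^t\iota)_s|\le\Lambda\kappa^t\chi(s)\qquad\text{for all $t\ge0$ and all $s$}.
\end{equation}
This is clear for $t=0$. For $1\le t\le5\log n$, let $q$ be the least even integer with $qt\ge5\log n$. Then $qt\le15\log n$. By \eqref{eq:open} and Markov's inequality, the bound fails for a given pair $(s,t)$ with probability at most $4^{-qt}\le n^{-6}$. A union bound covers all such pairs. For $t>5\log n$ we have $2^{-t}\le n^{-3}$, so on the event $\|\widehat\cN\|\le2\theta$,
\[
\|(\cN\cW)^t\iota\|=\|\cW^{-1/2}\widehat\cN^t\zeta\|\le\eta^{-1/2}(2\theta)^t\sqrt n\le\eta^{-1/2}n^{-5/2}\kappa^t .
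\]
This implies \eqref{eq:Npowers} for large $n$, because $\chi(s)\ge n^{-1/16}$.

Finally, $\|\widehat\cR^t-\widehat\cN^t\|\le t(3\theta)^{t-1}/n\le\kappa^t/(\theta n)$. Hence, for large $n$,
\[
\|\cR^t\iota-(\cN\cW)^t\iota\|\le\eta^{-1/2}\theta^{-1}n^{-1/2}\kappa^t\le\kappa^td^{-1/16}.
\]
Together with \eqref{eq:Npowers}, this gives \eqref{eq:powers}.
\end{proof}

Call a vertex $i$ \emph{stable} if $W_{ii}=1$. The following second moment estimate is proved in Appendix~\ref{app:stable}.

\begin{lemma}[The signal is preserved]\label{lem:stable}
If $\delta\le\delta_0$, then with high probability at least $0.99n$ vertices are stable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}, parts (1) and (2)]
We work on the events of Lemmas~\ref{lem:noise} and~\ref{lem:stable}. The rank-one term in \eqref{eq:M} has nonzero eigenvalue $\frac\rho n\sum_iW_{ii}$. This lies in $[0.98,1]$, since $\rho\ge1-2\delta_0\ge0.9975$. Part (1) now follows from Weyl's inequality and $\|\widehat\cR\|\le0.01$.

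By \eqref{eq:T}, the equation $\cT Y=\lambda Y$ reads
\[
(\lambda-\cR)Y=\Big(\frac\rho n\,\iota^{\mathsf T}\cW Y\Big)\iota .
\]
The spectral radius of $\cR$ is at most $\kappa<\lambda$, so $\lambda-\cR$ is invertible. Hence the scalar in parentheses is nonzero, and we may scale $Y$ so that it equals $\lambda$. Then
\begin{equation}\label{eq:neumann}
Y=\sum_{t\ge0}\lambda^{-t}\cR^t\iota .
\end{equation}
Since $\kappa/\lambda\le1/97$, the bound \eqref{eq:powers} gives, for every state $s$,
\[
|Y_s-\iota_s|\le2\Lambda\chi(s)\sum_{t\ge1}97^{-t}=\frac{\Lambda\chi(s)}{48}.
\]
Part (2) follows from the bounds on $\Lambda$ noted above.
\end{proof}

\section{Performance of the Spectral Algorithm}\label{sec:performance}

When $d\ge C_0\log n$, part (3) of Theorem~\ref{thm:structure} is contained in part (2). For smaller $d$ we need a lower bound on the diagonal entries of $Y$ that applies even to vertices of low degree. We first reduce this to a statement about a bounded power of $\cT$.

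\subsection{Approximation by a Bounded Power}

\begin{lemma}\label{lem:power}
On the events of Lemmas~\ref{lem:noise} and~\ref{lem:stable}, there is $\beta\in(0,2]$ such that
\[
\|\cT^t\iota-\beta\lambda^tY\|_\infty\le C(t+1)\kappa^t\qquad\text{for all }t\ge1 .
\]
\end{lemma}

\begin{proof}
Put $\beta_0=1$, and for $m\ge1$ put
\[
\beta_m=\lambda^{-m}\,\frac\rho n\,\iota^{\mathsf T}\cW\cT^{m-1}\iota=\lambda^{-m}\,\frac\rho n\,\zeta^{\mathsf T}\cM^{m-1}\zeta .
\]
By \eqref{eq:T}, $\cT^{t+1}\iota=\cR\cT^t\iota+\lambda^{t+1}\beta_{t+1}\iota$. Induction on $t$ gives
\begin{equation}\label{eq:renewal}
\lambda^{-t}\cT^t\iota=\sum_{m=0}^t\beta_{t-m}\lambda^{-m}\cR^m\iota .
\end{equation}
Let $\psi$ be a unit leading eigenvector of $\cM$, and set $\beta=\frac\rho{n\lambda}\langle\zeta,\psi\rangle^2$. Since $\psi$ is proportional to $\cW^{1/2}Y$ and $\iota^{\mathsf T}\cW Y\ne0$, we have $\beta>0$. Since $\|\zeta\|^2\le n$, we have $\beta\le1/\lambda\le2$.

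All other eigenvalues of $\cM$ lie in $[-\kappa,\kappa]$, so the spectral theorem gives
\[
|\beta_m-\beta|\le\kappa^{-1}(\kappa/\lambda)^m
\]
for $m\ge1$. The same bound is trivial for $m=0$. Subtract $\beta$ times \eqref{eq:neumann} from \eqref{eq:renewal}, and use $\|\cR^m\iota\|_\infty\le2C_0\kappa^m$. We obtain
\[
\|\lambda^{-t}\cT^t\iota-\beta Y\|_\infty\le2C_0\kappa^{-1}(t+1)(\kappa/\lambda)^t+4C_0\sum_{m>t}(\kappa/\lambda)^m\le C(t+1)(\kappa/\lambda)^t .\qedhere
\]
\end{proof}

\subsection{Logarithmic Degrees}
The following lemma is the only place where the sharp constant in \eqref{eq:threshold} is used.

\begin{lemma}\label{lem:local}
Suppose that \eqref{eq:threshold} holds for a fixed $\varepsilon>0$, and that $d\le C_0\log n$. There is $c>0$, depending only on $\varepsilon$, such that for every fixed $t\ge1$, with high probability,
\[
\min_i\,(\cT^t\iota)_{(i,i)}\ge c\,\eta\,3^{-t}.
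\]
\end{lemma}

\begin{proof}
Here $p=O(\log n/n)$. With high probability, all degrees in $G$ and $G'$ are at most $\log^2n$.

\smallskip
\noindent\emph{Removing the centering.}
The entry $(\cT^t\iota)_{(i,i)}$ is the sum of $\prod_{\tau=1}^tA_{i_{\tau-1}i_\tau}B_{j_{\tau-1}j_\tau}W_{i_\tau j_\tau}$ over all sequences with $i_0=j_0=i$ and $i_t=j_t$. Substitute the definitions of $A$ and $B$, and expand into $4^t$ terms.

Consider a term that contains $p(J-I)$ at least once. Since the weights lie in $[0,1]$, its absolute value is at most $d^{-t}(M_1\cdots M_{2t})_{ii}$, where each $M_\tau$ is one of $G,G',pJ$ and at least one equals $pJ$. These matrices have row and column sums at most $\log^2n$. So the term is at most $p(\log n)^{4t}=o(1)$, uniformly in $i$.

The remaining term involves only $G$, $G'$ and $W$, so all its summands are nonnegative. Keeping those with $i_\tau=j_\tau$ for every $\tau$, we obtain
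\begin{equation}\label{eq:positive}
(\cT^t\iota)_{(i,i)}\ge d^{-t}\sum_{\substack{\text{walks }i=i_0,i_1,\dots,i_t\\ \text{in }G\cap G'}}\ \prod_{\tau=1}^tW_{i_\tau i_\tau}-o(1).
\end{equation}

\smallskip
\noindent\emph{The intersection graph.}
Condition on the graphs $G\setminus G'$ and $G'\setminus G$. They determine the set $V_{\rm st}$ of stable vertices. We may assume that their degrees are at most $\log^2n$ and, by Lemma~\ref{lem:stable}, that $|V_{\rm st}|\ge0.99n$. Each remaining pair belongs to $G\cap G'$ independently with probability $p'=p(1-\delta)/(1-2p\delta)$. For large $n$,
\[
np'\ge(1+\varepsilon)\log n\qquad\text{and}\qquad0.99d\le np'\le2d .
\]
In the rest of the proof, degrees and neighbors refer to $G\cap G'$.

Each degree is binomial with mean $\mu\ge\max\{(1+\varepsilon/2)\log n,\ d/2\}$. By the Chernoff bound, for $a\in(0,1)$ it is at most $a\mu$ with probability at most $\exp(-(1-a+a\log a)\mu)$. Choose $a$ so small that $(1+\varepsilon/2)(1-a+a\log a)>1$, and put $c=a/2$. By a union bound, with high probability all degrees are at least $cd$.

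Call a vertex \emph{poor} if it has fewer than $d/2$ stable neighbors. We claim that with high probability no vertex has $40$ poor neighbors. Fix distinct vertices $i,w_1,\dots,w_{40}$. The numbers of neighbors of $w_1,\dots,w_{40}$ in $V_{\rm st}\setminus\{i,w_1,\dots,w_{40}\}$ are independent of each other and of the edges at $i$. Each is binomial with mean at least $0.97d$, so it is below $d/2$ with probability at most $\exp(-d/10)$. The claim therefore fails with probability at most
\[
n(np')^{40}\exp(-4d)\le n^{-1+o(1)}.
\]

\smallskip
\noindent\emph{Counting walks.}
Every vertex now has at least $cd-40\ge cd/2$ neighbors that are not poor. Every vertex that is not poor has at least $d/2-40\ge d/3$ stable neighbors that are not poor. So from every $i$ there are at least $(cd/2)(d/3)^{t-1}$ walks in which $i_2,\dots,i_t$ are stable. Each has weight at least $\eta$. By \eqref{eq:positive},
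\[
(\cT^t\iota)_{(i,i)}\ge\tfrac32\,c\,\eta\,3^{-t}-o(1)\ge c\,\eta\,3^{-t}.\qedhere
\]
\end{proof}

\subsection{Exact Recovery}

\begin{proof}[Proof of Theorem~\ref{thm:structure}, part (3)]
By part (2), and by passing to subsequences, we may assume that $d\le C_0\log n$. Let $c$ be the constant of Lemma~\ref{lem:local}, and let $C$ be that of Lemma~\ref{lem:power}. Since $\kappa<1/3$, we can fix $t=t(\varepsilon)$ with $C(t+1)\kappa^t\le\frac12c\eta3^{-t}$. The two lemmas show that, with high probability,
\[
\beta\lambda^tY_{ii}\ge\tfrac12\,c\,\eta\,3^{-t}\qquad\text{for all }i .
\]
Since $0<\beta\le2$ and $0<\lambda\le1.01$, we conclude that $Y_{ii}\ge c\eta4^{-t-1}$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition \eqref{eq:threshold} implies $np\ge\log n$, so Theorem~\ref{thm:structure} applies. By part (1), the vector $Y$ is unique up to a nonzero scalar, and this scalar does not affect the output. Since $d\to\infty$, parts (2) and (3) give, with high probability,
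\[
\min_i|Y_{ii}|\ge c(\varepsilon)>C_0d^{-1/16}\ge\max_{i\ne j}|Y_{ij}| .
\]
Hence $\hat\pi(i)=i$ for every $i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
The graphs of positive entries follow $\CER_n(1/2,\delta,\pi)$, where $\delta$ is the probability that $X_{12}$ and $X_{12}+\sigma\xi_{12}$ have different signs. By rotational invariance of $(X_{12},\xi_{12})$, this probability is the fraction of the unit circle covered by two arcs of length $\arctan\sigma$ each. So $\delta\le\sigma/3\le\delta_0$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFWZ} E.~Abbe, J.~Fan, K.~Wang, and Y.~Zhong. Entrywise eigenvector analysis of random matrices with low expected rank. \emph{Ann. Statist.}, 48, 2020.

\bibitem{CWY} J.~Cheng, Z.~Wang, and L.~Ying. Near-quadratic error-free graph matching above Otter's threshold via approximate local tree correlation testing. arXiv:2611.02281, 2026.

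\bibitem{CK} D.~Cullina and N.~Kiyavash. Improved achievability and converse bounds for Erd\H{o}s--R\'enyi graph matching. In \emph{ACM SIGMETRICS}, 2016.

\bibitem{DL} J.~Ding and Z.~Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv:2306.00266, 2023.

\bibitem{DMWX} J.~Ding, Z.~Ma, Y.~Wu, and J.~Xu. Efficient random graph matching via degree profiles. \emph{Probab. Theory Related Fields}, 179, 2021.

\bibitem{EBW} J.~Eldridge, M.~Belkin, and Y.~Wang. Unperturbed: spectral analysis beyond Davis--Kahan. In \emph{Algorithmic Learning Theory}, 2018.

\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau, and J.~Yin. Spectral statistics of Erd\H{o}s--R\'enyi graphs I: Local semicircle law. \emph{Ann. Probab.}, 41, 2013.

\bibitem{FMWX1} Z.~Fan, C.~Mao, Y.~Wu, and J.~Xu. Spectral graph matching and regularized quadratic relaxations I: Algorithm and Gaussian analysis. \emph{Found. Comput. Math.}, 23, 2023.

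\bibitem{FMWX2} Z.~Fan, C.~Mao, Y.~Wu, and J.~Xu. Spectral graph matching and regularized quadratic relaxations II: Erd\H{o}s--R\'enyi graphs and universality. \emph{Found. Comput. Math.}, 23, 2023.

\bibitem{Feizi} S.~Feizi, G.~Quon, M.~Recamonde-Mendoza, M.~M\'edard, M.~Kellis, and A.~Jadbabaie. Spectral alignment of graphs. arXiv:1602.04181, 2016.

\bibitem{FK} Z.~F\"uredi and J.~Koml\'os. The eigenvalues of random symmetric matrices. \emph{Combinatorica}, 1, 1981.

\bibitem{GLM} L.~Ganassali, M.~Lelarge, and L.~Massouli\'e. Spectral alignment of correlated Gaussian matrices. \emph{Adv. in Appl. Probab.}, 54, 2022.

\bibitem{LH} M.~Leordeanu and M.~Hebert. A spectral technique for correspondence problems using pairwise constraints. In \emph{IEEE International Conference on Computer Vision}, 2005.

\bibitem{MRT} C.~Mao, M.~Rudelson, and K.~Tikhomirov. Exact matching of random graphs with constant correlation. \emph{Probab. Theory Related Fields}, 186, 2023.

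\bibitem{MWXY} C.~Mao, Y.~Wu, J.~Xu, and S.~H.~Yu. Random graph matching at Otter's threshold via counting chandeliers. In \emph{ACM Symposium on Theory of Computing}, 2023.

\bibitem{Mas} L.~Massouli\'e. Computational thresholds in high-dimensional statistics: the case of graph alignment. arXiv:2510.24914, 2025.

\bibitem{MVVW} L.~Massouli\'e, S.~M.~Varma, L.~Vassaux, and I.~Waldspurger. Phase transition in convex relaxations for graph alignment. arXiv:2606.15581, 2026.

\bibitem{PG} P.~Pedarsani and M.~Grossglauser. On the privacy of anonymized networks. In \emph{ACM SIGKDD}, 2011.

\bibitem{SXB} R.~Singh, J.~Xu, and B.~Berger. Global alignment of multiple protein interaction networks with application to functional orthology detection. \emph{Proc. Natl. Acad. Sci. USA}, 105, 2008.

\bibitem{Ume} S.~Umeyama. An eigendecomposition approach to weighted graph matching problems. \emph{IEEE Trans. Pattern Anal. Mach. Intell.}, 10, 1988.

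\bibitem{VWM} S.~M.~Varma, I.~Waldspurger, and L.~Massouli\'e. Graph alignment via Birkhoff relaxation. arXiv:2503.05323, 2025.

\bibitem{WXY} Y.~Wu, J.~Xu, and S.~H.~Yu. Settling the sharp reconstruction thresholds of random graph matching. \emph{IEEE Trans. Inform. Theory}, 68, 2022.

\bibitem{ZT} S.~Zhang and H.~Tong. FINAL: Fast attributed network alignment. In \emph{ACM SIGKDD}, 2016.

\end{thebibliography}

\appendix

\section{Proof of the smoothing lemma}\label{app:smooth}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $Z_0,\dots,Z_m$ be independent copies of $Z$. Write $S^*$ for their sum and $\mu$ for its law. For $z$ with $p_z=\PR(Z=z)>0$, let $\mu_z$ be the law of $S+z$, and let $N_z$ be the number of indices $l$ with $Z_l=z$. By exchangeability,
\[
\mu_z(y)=\PR(S^*=y\mid Z_0=z)=\E\Big[\frac{N_z}{(m+1)p_z}\,\one\{S^*=y\}\Big].
\]
Since $N_z\sim\mathrm{Bin}(m+1,p_z)$, it follows that
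\[
\|\mu_z-\mu\|_1\le\E\Big|\frac{N_z}{(m+1)p_z}-1\Big|\le\frac1{\sqrt{mp_z}} .
\]
Because $\E\varphi(Z)=0$, we can write
\[
\nu=\sum_zp_z\varphi(z)\,(\mu_z\otimes\mu_z-\mu\otimes\mu).
\]
The measure in parentheses has norm at most $2\|\mu_z-\mu\|_1$. There are at most four values of $z$, so Cauchy--Schwarz gives
\[
\|\nu\|_1\le\frac2{\sqrt m}\sum_z\sqrt{p_z}\,|\varphi(z)|\le4\sqrt{\frac{\E[\varphi(Z)^2]}m}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:stable}}\label{app:stable}

\begin{proof}
Let $F_i$ be the indicator that $i$ is not stable. The difference $D_{ii}-D'_{ii}$ has mean zero and variance $2(n-1)p\delta\le4\delta d$. By Chebyshev's inequality,
\[
\E F_i\le\frac{4\delta}{\eta^2}\le\frac1{200}.
\]
The variable $F_i$ is a symmetric function of the $n-1$ independent and identically distributed variables $Z_{\{i,j\}}$, $j\ne i$. The variables $\E[F_i\mid Z_{\{i,j\}}]-\E F_i$ are projections of $F_i$ onto mutually orthogonal subspaces of $L^2$, and they have equal norms. By Bessel's inequality, each has variance at most $1/(n-1)$.

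For $i\ne j$, the variables $F_i$ and $F_j$ are independent given $Z_{\{i,j\}}$. Therefore
\[
\operatorname{Cov}(F_i,F_j)=\operatorname{Cov}\big(\E[F_i\mid Z_{\{i,j\}}],\ \E[F_j\mid Z_{\{i,j\}}]\big)\le\frac1{n-1}.
\]
Thus $\sum_iF_i$ has mean at most $n/200$ and variance at most $2n$. By Chebyshev's inequality, it is at most $n/100$ with high probability.
\end{proof}

\end{document}
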